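\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Lg}{\mathcal{L}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\df}{\coloneqq}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Positive harmonic functions on long-range percolation graphs:\\
a phase transition at $s=5d/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider long-range percolation on $\Zd$, $d\ge1$, in which nearest neighbors are always joined and other pairs $x,y$ are joined independently with probability of order $\abs{x-y}^{-s}$, $s>d$. Bounded harmonic functions on this graph are constant. We show that, almost surely, a nonconstant positive harmonic function exists if and only if $s\le 5d/4$. Above this threshold, in the transient case, we prove a Harnack inequality with a subpolynomial constant. At and below it, we construct a positive harmonic function along an infinite chain of long edges.
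\end{abstract}

\section{Introduction}\label{S1}

Random walk on a percolation cluster is expected to behave at large scales like the walk in the averaged medium. For supercritical nearest neighbor percolation, Barlow \cite{Barlow} proved Gaussian heat kernel bounds and a Harnack inequality, and deduced the \emph{strong Liouville property}: every positive harmonic function is constant. For long-range percolation there are results on recurrence and transience \cite{Baumler,Berger}, on-diagonal heat kernel bounds \cite{CCK,CS1}, and scaling limits \cite{BCKW,CS2}. Less is known about harmonic functions. Berger \cite{Berger} asked whether the infinite cluster carries nontrivial harmonic functions when $d<s<2d$. Benjamini and Curien \cite[Section~5.2]{BC} answered this in the negative for bounded functions. To our knowledge the question has remained open for positive functions.

We settle it for the following model, which includes the one in the main results of \cite{CCK}.

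\begin{assumption}\label{A1.1}
Let $d\ge1$ and $s>d$. The random graph $\omega$ has vertex set $\Zd$, and each pair $\{x,y\}$ is an edge with probability $p_{x-y}=p_{y-x}$, independently of the other pairs. Moreover,
\begin{itemize}
\item[(a)] $p_{x-y}=1$ if $x$ and $y$ are nearest neighbors in $\Zd$;
\item[(b)] $C_0^{-1}\abs{z}^{-s}\le p_z\le C_0\abs{z}^{-s}$ for all $z\ne0$ and some constant $C_0$.
\end{itemize}
\end{assumption}

The graph $\omega$ is connected and a.s.\ locally finite. A function $h$ is \emph{harmonic} at $u$ if
\begin{equation*}
\Lg h(u)\;\df\;\sum_{v\sim u}\bigl(h(v)-h(u)\bigr)\;=\;0\,.
\end{equation*}
Our main result, which combines Theorems~\ref{T4.5} and~\ref{T5.4}, is the following.
\begin{quote}
\emph{If $s>5d/4$, then a.s.\ every nonnegative harmonic function on $\omega$ is constant. If $d<s\le5d/4$, then a.s.\ $\omega$ carries a nonconstant positive harmonic function.}
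\end{quote}
In the second range the Poisson boundary is therefore trivial and the Martin boundary is not. The averaged medium shows no such transition, since the walk with conductances $p_{x-y}$ has the strong Liouville property for every $s$ \cite{CD}. The formula for the spectral dimension of $\omega$ \cite{CCK} does not single out $5d/4$ either.

The usual route to the strong Liouville property is a scale invariant Harnack inequality. That inequality can fail in the presence of long jumps \cite{BK,CKW}, and in our model a single edge destroys it. Single long edges also prevent the corrector from being everywhere sublinear \cite{BCKW}.

\begin{example}\label{E1.2}
Let $d\ge3$, and let $B_r$ be the box of radius $r$ about the origin. Suppose that $u\in B_r$ is adjacent to a vertex $v\notin B_{2r}$ which has no other neighbor in $B_{2r}$. The expected number of such edges is of order $r^{2d-s}$. Let $g$ vanish off $B_{2r}$ and solve $-\Lg g=\Ind_{\{u\}}$ in $B_{2r}$. Then $h=g+\Ind_{\{v\}}$ is nonnegative and harmonic in $B_{2r}$, and $h(u)\ge1/\deg u$. Put $\theta=\min_{B_r}h$. The Dirichlet energy of $g\wedge\theta$ is at most $\theta$, while the lattice edges alone contribute at least $c\,\theta^2r^{d-2}$ to it. Hence $\max_{B_r}h/\min_{B_r}h\ge c\,r^{d-2}/\deg u$.
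\end{example}

The threshold has an informal explanation. Let $\gamma=(s-d)/d$, and suppose that the Green function at distance $r$ is typically $r^{-\beta}$. An edge of length $e^{L}$ can be found within distance $e^{\gamma L}$ of a given point. Consider a chain of edges of rapidly increasing lengths $e^{L_1},e^{L_2},\dots$, each starting this close to the end of the previous one. The walk follows the chain up to the start of edge $k+1$ with probability about $e^{-\beta\gamma(L_1+\dots+L_{k+1})}$, and gets there directly with probability about $e^{-\beta L_k}$. So the chain should define a new boundary point when
\begin{equation}\label{E-heur}
L_k\;\ge\;\gamma\,(L_1+\dots+L_{k+1})\qquad\text{for all }k\,.
\end{equation}
This has a positive solution exactly when $\gamma t^2-t+1$ has a real root, that is, when $\gamma\le1/4$.

Several tools in the proofs are borrowed. Spectral gap bounds with logarithmic losses, and their use in Nash's argument, appear for this model in \cite{CS1}. We need a smaller exceptional probability, which we obtain by the effective resistance method of \cite{SS}. We remove the long jumps and regard nonnegative solutions as supersolutions for the killed operator that remains. This splitting is used for heat kernels in \cite{BGK}, and for diffusions with singular jump kernels in \cite{ACPZ}. We also use exponential weights as in \cite{CT}, Moser's logarithmic estimate \cite{Moser}, the entropy method of \cite{BDKY}, and a size-biasing argument in the spirit of \cite{LPP}.

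Section~\ref{S2} collects estimates for the walk whose long edges have been removed. In Section~\ref{S3} we bound the Green function from below, and show that an atypically large value is always accounted for by one long edge. Section~\ref{S4} treats the case $s>5d/4$, and Section~\ref{S5} the case $s\le5d/4$.

\subsection{Notation}\label{S1.1}
We set
\begin{equation*}
\alpha\df s-d\,,\qquad\kappa\df\alpha\wedge2\,,\qquad\beta\df d-\kappa\,,\qquad\gamma\df\alpha/d\,.
\end{equation*}
The supremum norm on $\Zd$ is $\abs{\,\cdot\,}$, and the \emph{length} of an edge $uv$ is $\abs{u-v}$. We let $B_r(x)\df\{y\colon\abs{y-x}\le r\}$ and $B_r\df B_r(0)$. A \emph{cube} of side $\rho$ is a translate of $\{1,\dots,\rho\}^d$, where $\rho$ is a power of $2$. The mean of $f$ over $Q$ is $f_Q$, the cardinality of $A$ is $\abs A$, and $\norm{\,\cdot\,}$ is the $\ell^2$ norm.

For a subgraph $\omega'$ of $\omega$ we write $\Lg_{\omega'}$ for its Laplacian, and $\En_{\omega'}(f)\df\sum_{uv\in\omega'}(f(u)-f(v))^2$. We let $\En\df\En_\omega$, and $\En_Q$ is the same sum over the edges of $\omega$ with both ends in $Q$. The graph $\omega_\ell$ consists of the edges of $\omega$ of length less than $\ell$, and $\omega_\infty\df\omega$.

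The letter $N$ denotes a large power of $2$, and
\begin{equation*}
\lambda\df\log N\,,\quad\Lambda\df\exp(\lambda^{3/4})\,,\quad D\df[-8N,8N)^d\cap\Zd\,,\quad D^*\df[-16N,16N)^d\cap\Zd\,.
\end{equation*}
Positive constants $c,C$ depend only on $d,s,C_0$ and may change from line to line. Inequalities involving $N$ are claimed for large $N$; in particular $\lambda^C\le\Lambda=N^{o(1)}$. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$, uniformly in the other parameters. For example, $e^{-\Lambda}$ is negligible. An event holds \emph{with overwhelming probability} (w.o.p.) if the probability of its complement is negligible. We intersect polynomially many such events without comment. If $Z$ is a sum of independent $[0,1]$-valued variables, we use the Chernoff bounds
\begin{equation}\label{E-Ch}
\Prob(Z\ge t)\le(e\,\Exp Z/t)^t\,,\qquad\Prob(Z\le\Exp Z/2)\le e^{-\Exp Z/8}\,.
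\end{equation}

\section{The truncated walk}\label{S2}

In this section and the next we assume that $\beta>0$. This excludes only the cases $d\le2$, $s\ge2d$.

\subsection{A Poincar\'e inequality}
Define
\begin{equation*}
V_\ell(u)\df\sum_{v\sim u}\Bigl(1\wedge\frac{\abs{u-v}}{\ell}\Bigr)^2,\qquad V_\ell(Q)\df\sum_{u\in Q}V_\ell(u)\,.
\end{equation*}

\begin{lemma}\label{L2.1}
W.o.p., for every cube $Q\subset D^*$, of side $\rho$ say, every function $f$, and every integer $1\le\ell\le4N$,
\begin{align}
\sum_{u\in Q}(f(u)-f_Q)^2&\;\le\;\lambda^C\rho^\kappa\,\En_Q(f)\,,\label{E-Poin}\\
V_\ell(Q)&\;\le\;C\varsigma\rho^d\ell^{-\kappa}+\lambda^{3/2}\,,\label{E-V}
\end{align}
where $\varsigma=\lambda$ if $\alpha=2$, and $\varsigma=1$ otherwise.
\end{lemma}

\begin{proof}
The variable $V_\ell(Q)$ is a sum over pairs of independent terms in $[0,2]$, with mean at most $C\varsigma\rho^d\ell^{-\kappa}$. So \eqref{E-V} follows from \eqref{E-Ch}. If $\alpha\ge2$, the lattice edges alone give \eqref{E-Poin}, with a constant in place of $\lambda^C$.

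Let $\alpha<2$. Write $\bar\En\df\Exp\,\En_Q$, and let $\En^0$ be the energy of the lattice edges in $Q$. By Assumption~\ref{A1.1}(b), every cube $Q'\subset Q$ of side $\rho'$ satisfies
\begin{equation}\label{PL2.1A}
\sum_{Q'}(f-f_{Q'})^2\;\le\;C(\rho')^{\alpha}\,\bar\En(f)\,.
\end{equation}
Hence the means of $f$ over $Q'$ and over a subcube of half its side differ by at most $C(\rho')^{-\beta/2}\bar\En(f)^{1/2}$. Let $\rho_0$ be the least power of $2$ exceeding $\lambda^{2/\beta}$. Given $u\in Q$, sum these differences over the dyadic subcubes containing $u$, down to side $\rho_0\wedge\rho$, and use lattice paths inside the last one. This gives
\begin{equation}\label{PL2.1B}
(f(u)-f_Q)^2\le C\bigl(\rho_0\En^0(f)+\rho_0^{-\beta}\bar\En(f)\bigr)\le C\lambda^{-2}\mathcal F(f)\,,
\end{equation}
where $\mathcal F\df J\En^0+\bar\En$ and $J\df\lceil\rho_0\lambda^2\rceil$.

Equip the functions on $Q$, modulo constants, with the inner product $\mathcal F$. The form $J\En^0+\En_Q$ has mean $\mathcal F$. It is a sum of independent nonnegative forms of rank at most one, each of norm at most $C\lambda^{-2}$ by \eqref{PL2.1B}. The matrix Chernoff bound \cite[Theorem~1.1]{Tropp} states that a sum of independent positive semidefinite $n\times n$ matrices of norm at most $\epsilon$, whose mean is the identity, has least eigenvalue at least $1/2$ except with probability $ne^{-1/(8\epsilon)}$. Thus w.o.p.\ $(J+1)\En_Q\ge J\En^0+\En_Q\ge\bar\En/2$, and \eqref{E-Poin} follows from \eqref{PL2.1A}.
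\end{proof}

If $Q'\subset Q$ is a cube of side $\rho/2$, then \eqref{E-Poin} gives
\begin{equation}\label{E-child}
(f_{Q'}-f_Q)^2\;\le\;\lambda^C\rho^{-\beta}\,\En_Q(f)\,.
\end{equation}

\subsection{Green matrices}
Let $\omega'\subset\omega$ contain the lattice edges, let $\mu\ge0$, and let $U\ge0$ be a function. The operator $\mu+U-\Lg_{\omega'}$ on $D$, acting on functions that vanish off $D$, is positive definite. We call its inverse $S$ a \emph{Green matrix}, and extend it by zero off $D\times D$. It is given by
\begin{equation}\label{E-path}
S(x,z)\;=\;\sum_{\pi}\;\prod_{i=0}^n\bigl(\mu+U(\pi_i)+\deg_{\omega'}\pi_i\bigr)^{-1},
\end{equation}
where the sum is over all paths $\pi=(\pi_0,\dots,\pi_n)$ in $\omega'$ from $x$ to $z$ that stay in $D$. Recall that $S(x,u)/S(u,u)$ is the probability that the killed walk from $x$ visits $u$. We use the standard relations $S(u,u)=\sup_f f(u)^2/\langle f,S^{-1}f\rangle$ and
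\begin{equation}\label{E-3G}
S(x,u)\le S(u,u)\,,\qquad S(x,u)S(u,z)\le S(u,u)S(x,z)\,,\qquad\mu\sum_uS(x,u)\le1\,.
\end{equation}
If $S'$ is obtained by adding $\Ind_{\{u\}}$ to $U$, then
\begin{equation}\label{E-kill}
S'(x,z)\;=\;S(x,z)-\frac{S(x,u)S(u,z)}{1+S(u,u)}\;\ge\;\frac{S(x,z)}{1+S(u,u)}\,.
\end{equation}

\begin{definition}\label{D2.2}
A \emph{scale} is a number $\ell\in\{2,4,8,\dots,N\}$. Put $T_\ell\df\ell^\kappa/\Lambda$. A Green matrix is \emph{of scale $\ell$} if $\omega'\supset\omega_\ell$ and $\mu=1/T_\ell$. With $U_\ell(u)$ the number of edges at $u$ of length at least $\ell$, define
\begin{equation*}
R_\ell\df(T_\ell^{-1}-\Lg_{\omega_\ell})^{-1},\qquad\widetilde R_\ell\df(T_\ell^{-1}+U_\ell-\Lg_{\omega_\ell})^{-1},\qquad G\df(-\Lg)^{-1}.
\end{equation*}
We also put $T_\infty\df\infty$ and $R_\infty\df G$. The heat kernel of $\Lg_{\omega_\ell}$, killed off $D$, is denoted by $q^\ell_t$.
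\end{definition}

Thus $R_\ell=\int_0^\infty e^{-t/T_\ell}q_t^\ell\,dt$, and $\widetilde R_\ell\le G$ by \eqref{E-path}.

\begin{lemma}\label{L2.3}
On the event of Lemma~\ref{L2.1}, the following hold for all scales $\ell$ and all $x,z\in D$.
\begin{itemize}
\item[\textup{(a)}] The degrees in $D$, the entries of $G$, and the entries of every Green matrix of scale $\ell$ are at most $\lambda^C$.
\item[\textup{(b)}] For $0<T\le(\ell\wedge N)^\kappa$ and $A\subset D$, with $\ell=\infty$ also allowed,
\begin{gather}
\int_T^\infty e^{-t/T_\ell}q^\ell_t(x,z)\,dt\;\le\;\lambda^CT^{-\beta/\kappa}\,,\label{E-tail}\\
\sum_{u\in A}R_\ell(x,u)\le\lambda^C\abs A^{\kappa/d}\,,\qquad\sum_uR_\ell(x,u)^{d/\beta}\le\lambda^C\,.\label{E-vol}
\end{gather}
\item[\textup{(c)}] If $\abs{x-z}\ge\ell\Lambda^2$, then $R_\ell(x,z)\le2T_\ell e^{-\Lambda}$.
\item[\textup{(d)}] For a Green matrix of scale $\ell$, the paths with more than $\Lambda^2$ steps of length at least $\ell$ contribute at most $2T_\ell e^{-\Lambda}$ to \eqref{E-path}.
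\end{itemize}
\end{lemma}

\begin{proof}
Let $f$ vanish off $D$. For $u\in D$, let $Q_\rho(u)$ be the cube containing $u$ in the partition of $D$ into cubes of side $\rho$. By \eqref{E-child} and the Cauchy--Schwarz inequality,
\begin{equation*}
f(u)^2\;\le\;\lambda^C\Bigl(\sum_{\rho\le\ell}\rho^{-\beta}\En_{Q_\rho(u)}(f)+\ell^{-d}\sum_{Q_\ell(u)}f^2\Bigr).
\end{equation*}
By \eqref{E-V}, $V_\ell(Q)\le\lambda^C\rho^\beta$ for cubes of side $\rho\le\ell$. Therefore
\begin{equation}\label{E-form}
\max_uf(u)^2+\sum_uV_\ell(u)f(u)^2\;\le\;\lambda^C\bigl(\En_{\omega_\ell}(f)+\ell^{-\kappa}\norm f^2\bigr).
\end{equation}
Since $\abs D\le\abs{D^*}/2$, \eqref{E-Poin} with $Q=D^*$ gives
\begin{equation}\label{E-gap}
\norm f^2\;\le\;\lambda^CN^\kappa\,\En(f)\,.
\end{equation}
Part (a) follows from \eqref{E-form}, \eqref{E-gap}, the variational formula for $S(u,u)$, and $\deg u=V_1(u)$.

For (b), let $\rho\le\ell\wedge N$. Summing \eqref{E-Poin} over the cubes of side $\rho$ gives
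$\norm f^2\le\lambda^C\rho^\kappa\En_{\omega_\ell}(f)+\rho^{-d}(\sum\abs f)^2$.
Apply this to $f=q^\ell_t(x,\cdot)$, for which $\norm f^2=q^\ell_{2t}(x,x)$ has time derivative $-2\En_{\omega_\ell}(f)$. We get
\begin{equation*}
q^\ell_{2t}(x,x)\;\le\;\rho^{-d}+\exp(-2t\lambda^{-C}\rho^{-\kappa})\,.
\end{equation*}
Taking $\rho^\kappa$ comparable to $t\lambda^{-C-2}$, or using $q_t^\ell\le1$ if $t\le\lambda^{C+2}$, we obtain $\max q^\ell_t\le\lambda^Ct^{-d/\kappa}$ for $t\le(\ell\wedge N)^\kappa$. Later times contribute at most $T_\ell e^{-\Lambda}$ to \eqref{E-tail} if $\ell<\infty$. If $\ell=\infty$, they contribute at most $\lambda^CN^{\kappa-d}$, by \eqref{E-gap}. This proves \eqref{E-tail}.

It follows that $\sum_{A}R_\ell(x,\cdot)\le T+\lambda^C\abs AT^{-\beta/\kappa}$. If $\abs A\le(\ell\wedge N)^d$, take $T=\abs A^{\kappa/d}$. For larger $A$, use $\sum R_\ell(x,\cdot)\le T_\ell$ if $\ell<\infty$, and take $T=N^\kappa$ if $\ell=\infty$. This gives the first bound in \eqref{E-vol}. It shows that the $n$th largest value of $R_\ell(x,\cdot)$ is at most $\lambda^Cn^{-\beta/d}$, which gives the second.

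For (c), let $\psi(u)\df\abs{u-x}/(\ell\Lambda)$. Then
\begin{equation*}
\langle f,e^\psi R_\ell^{-1}e^{-\psi}f\rangle=T_\ell^{-1}\norm f^2+\En_{\omega_\ell}(f)-2\sum_{uv\in\omega_\ell}\bigl(\cosh(\psi(u)-\psi(v))-1\bigr)f(u)f(v)\,.
\end{equation*}
The last term is at most $\Lambda^{-2}\sum V_\ell f^2$ in absolute value. By \eqref{E-form}, the right side is at least $\norm f^2/(2T_\ell)$. So $e^\psi R_\ell e^{-\psi}$ has norm at most $2T_\ell$, and (c) follows.

For (d), multiply by $e^{1/\Lambda}$ the off-diagonal entries of $S^{-1}$ that belong to edges of length at least $\ell$. This lowers the quadratic form by at most $2\Lambda^{-1}\sum V_\ell f^2$. By \eqref{E-form}, the new matrix has least eigenvalue at least $1/(2T_\ell)$. Its off-diagonal entries are nonpositive, so its inverse is given by its Neumann series. That series is \eqref{E-path} with an extra factor $e^{1/\Lambda}$ for each step of length at least $\ell$. Its sum is at most $2T_\ell$, which proves (d).
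\end{proof}

\subsection{Killing at the long edges}
The next lemma shows that killing the walk at the long edges, instead of removing them, costs only a subpolynomial factor.

\begin{lemma}\label{L2.4}
W.o.p., $G(x,z)\ge\widetilde R_\ell(x,z)\ge\Lambda^{-1}R_\ell(x,z)$ for all scales $\ell$ and all $x,z$ with $R_\ell(x,z)\ge e^{-\lambda^2}$.
\end{lemma}

\begin{proof}
Fix $\ell,x,z$, write $R=R_\ell$ and $T=T_\ell$, and condition on $\omega_\ell$. Assume that $R(x,z)\ge e^{-\lambda^2}$. Let $\tau(u)\df R(x,u)R(u,z)/R(x,z)$. This is the mean time spent at $u$ by the walk on $\omega_\ell$ from $x$, conditioned to stay in $D$ up to an independent exponential time of mean $T$ and to be at $z$ at that time. Splitting the integral below at $t=2T\lambda^2$, we find
\begin{equation*}
\sum_u\tau(u)\;=\;\frac1{R(x,z)}\int_0^\infty te^{-t/T}q^\ell_t(x,z)\,dt\;\le\;3T\lambda^2\,.
\end{equation*}
Hence $Z\df\sum_{uv\in\omega\setminus\omega_\ell}1\wedge(\tau(u)+\tau(v))$ has conditional mean at most $C\ell^{-\alpha}T\lambda^2\le C\lambda^2/\Lambda$. By \eqref{E-Ch}, $Z\le\sqrt\lambda$ except with probability $\exp(-c\lambda^{5/4})$.

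Call an edge $uv\in\omega\setminus\omega_\ell$ \emph{light} if $\tau(u)+\tau(v)\le1$, and let $U(u)$ be the number of light edges at $u$. By the Feynman--Kac formula and Jensen's inequality, adding the potential $U$ multiplies $R(x,z)$ by at least $\exp(-\sum U\tau)\ge e^{-Z}$. There are at most $Z$ other edges in $\omega\setminus\omega_\ell$, and each adds unit killing at no more than two vertices. By \eqref{E-kill} and Lemma~\ref{L2.3}(a),
\begin{equation*}
\widetilde R_\ell(x,z)\;\ge\;e^{-\sqrt\lambda}\,(1+\lambda^C)^{-2\sqrt\lambda}\,R(x,z)\;\ge\;\Lambda^{-1}R(x,z)\,.\qedhere
\end{equation*}
\end{proof}

\section{Estimates for the Green function}\label{S3}

\subsection{The lower bound}

\begin{theorem}\label{T3.1}
W.o.p., $G(x,z)\ge\Lambda^{-C}(1+\abs{x-z})^{-\beta}$ for all $x,z\in B_N$.
\end{theorem}

\begin{proof}
It suffices to treat $r\df\abs{x-z}\ge\Lambda^{C_1}$, with $C_1$ a large constant. For closer points, apply the second inequality in \eqref{E-3G} with a point $u\in B_N$ whose distances to $x$ and $z$ lie in $[\Lambda^{C_1},4\Lambda^{C_1}]$.

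Let $\ell$ be the largest scale not exceeding $r\Lambda^{-3}$, and put $T\df T_\ell$ and $\varrho\df\ell\Lambda^2$. If $k(u)$ is the number of edges of $\omega_\ell$ from $u$ to $\Zd\setminus D$, then $\sum_uR_\ell(x,u)(T^{-1}+k(u))=1$. Since $k=0$ on $B_\varrho(x)$, Lemma~\ref{L2.3}(c) shows that $R_\ell(x,\cdot)$ has mass at least $T/2$ on $B_\varrho(x)$. It then has mass at least $T/4$ on
\begin{equation*}
A_x\df\bigl\{u\in B_\varrho(x)\colon R_\ell(x,u)\ge T/(4\abs{B_\varrho})\bigr\}\,.
\end{equation*}
By \eqref{E-vol} and Lemma~\ref{L2.4}, w.o.p.
\begin{equation}\label{PT3.1A}
\abs{A_x}\ge\Lambda^{-C}r^d\,,\qquad\widetilde R_\ell(x,\cdot)\ge\Lambda^{-C}r^{-\beta}\quad\text{on }A_x\,,
\end{equation}
with $C$ independent of $C_1$. The same holds for $z$.

\smallskip\noindent\textbf{Case 1.} Let $\alpha\le2$. The sets $A_x$ and $A_z$ are determined by $\omega_\ell$, and every pair in $A_x\times A_z$ has length in $[r/2,2r]$. Given $\omega_\ell$, if both sets have the size stated in \eqref{PT3.1A}, the number of edges between them has mean at least $\Lambda^{-C}r^{2d-s}=\Lambda^{-C}r^\beta$. This exceeds $\Lambda$ if $C_1$ is large, so w.o.p.\ the number is at least half its mean. Keeping in \eqref{E-path} only the paths with exactly one step of length at least $\ell$, we get
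\begin{equation*}
G(x,z)\;\ge\sum_{u\in A_x,\ v\in A_z,\ u\sim v}\widetilde R_\ell(x,u)\widetilde R_\ell(v,z)\;\ge\;\Lambda^{-C}r^{-\beta}\,.
\end{equation*}

\noindent\textbf{Case 2.} Let $\alpha>2$, so that $\beta=d-2$. Put $f\df G(x,\cdot)$, and $F\df\log f$ on $D$. Choose a cube $Q\subset[-2N,2N)^d$ of side at most $4r$ that contains $A_x\cup A_z$. For a dyadic subcube $Q'$ of side $\rho$, let $\eta\df(1-\operatorname{dist}(\cdot,Q')/\rho)^+$, which is supported in $D$. Since $-\Lg f\ge0$ on $D$, summation by parts gives
\begin{equation*}
0\;\le\;-\sum_D\frac{\eta^2}f\,\Lg f\;=\;\En(\eta)-\sum_{uv\in\omega,\ u,v\in D}f(u)f(v)\Bigl(\frac{\eta(u)}{f(u)}-\frac{\eta(v)}{f(v)}\Bigr)^2 .
\end{equation*}
Using $(a-b)^2/(ab)\ge(\log a-\log b)^2$ and \eqref{E-V}, we obtain
\begin{equation}\label{PT3.1B}
\En_{Q'}(F)\;\le\;\En(\eta)\;\le\sum_{u\colon\eta(u)>0}V_\rho(u)\;\le\;C(\rho^{d-2}+\lambda^{3/2})\,.
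\end{equation}

Let $\rho_0$ be the least power of $2$ with $\rho_0^{d-2}\ge\lambda^{3/2}$. Let $\bar F$ be obtained by averaging $F$ over the dyadic subcubes of $Q$ of side $\rho_0$. In the present case \eqref{E-Poin} and \eqref{E-child} hold with a constant in place of $\lambda^C$. By \eqref{PT3.1B} and \eqref{E-Poin}, the mean oscillation of $\bar F$ on every dyadic subcube of $Q$ is at most $C$. By \eqref{PT3.1B} and \eqref{E-child}, summed over $\rho\le\rho_0$, we have $\abs{F-\bar F}\le C\lambda^{3/4}=C\log\Lambda$. The dyadic John--Nirenberg inequality \cite{JN}, applied to $\bar F$, now gives
\begin{equation*}
\bigl|\{u\in Q\colon\abs{F(u)-F_Q}>C\log\Lambda+t\}\bigr|\;\le\;Ce^{-ct}\abs Q\,,\qquad t>0\,.
\end{equation*}
Take for $t$ a large multiple of $\log\Lambda$, so that the right side is less than $(\abs{A_x}\wedge\abs{A_z})/2$. Since $f\ge\Lambda^{-C}r^{-\beta}$ on $A_x$, we get $e^{F_Q}\ge\Lambda^{-C}r^{-\beta}$. Hence $f\ge\Lambda^{-C}r^{-\beta}$ on at least half of $A_z$.

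Finally, since $f\ge0$, dropping its values at the far ends of the long edges gives $(U_\ell-\Lg_{\omega_\ell})f\ge-\Lg f\ge0$ on $D$. Therefore $f\ge T^{-1}\widetilde R_\ell f$, and by \eqref{PT3.1A} for $z$,
\begin{equation*}
f(z)\;\ge\;\Lambda^{-C}r^{-2}\,r^d\,r^{-2\beta}\;=\;\Lambda^{-C}r^{-\beta}\,.\qedhere
\end{equation*}
\end{proof}

\subsection{The upper bound}
There is no matching upper bound in general, because $x$ and $z$ may be close to the two ends of a long edge. We show that any excess can be attributed to a single edge.

\begin{theorem}\label{T3.2}
W.o.p., the following holds. Let $m$ be a scale, let $\ell>m$ be a scale or $\infty$, and let $x,z\in D$ satisfy $\abs{x-z}\ge m\Lambda^2$. Then
\begin{equation*}
R_\ell(x,z)\;\le\;\Lambda^C\Bigl(m^{-\beta}+\max_{(u,v)\in\Xi}R_m(x,u)\,R_\ell(v,z)\Bigr),
\end{equation*}
where $\Xi\df\{(u,v)\in D^2\colon uv\in\omega_\ell\setminus\omega_m\}$ and $\max\emptyset=0$.
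\end{theorem}

\begin{proof}
Fix $m,\ell,x,z$, and put $T\df T_m$ and $S\df(T^{-1}-\Lg_{\omega_\ell})^{-1}$. Then $S\le R_\ell$, and by \eqref{E-tail},
\begin{equation}\label{PT3.2A}
R_\ell(x,z)\;\le\;e\,S(x,z)+\Lambda^Cm^{-\beta}\,.
\end{equation}
For $(u,v)\in\Xi$, define $S^{uv}$ like $S$ but with the edge $uv$ removed. Adding unit killing at $u$ and $v$ to $S^{uv}$ gives the part of the path sum for $S$ that avoids $uv$. So \eqref{E-kill} yields
\begin{equation}\label{PT3.2B}
S^{uv}\;\le\;\lambda^CS\;\le\;\lambda^CR_\ell\,.
\end{equation}

The function $f\df S(\cdot,z)$ satisfies
\begin{equation*}
f(x)\;=\;R_m(x,z)+\sum_{u\in D}R_m(x,u)\sum_{v\colon uv\in\omega_\ell\setminus\omega_m}(f(v)-f(u))\,.
\end{equation*}
The terms with $v\notin D$ are nonpositive. For $(u,v)\in\Xi$ and $b\df\Ind_{\{v\}}-\Ind_{\{u\}}$ we have $S^{-1}=(S^{uv})^{-1}+bb^{\mathsf T}$, and therefore
\begin{equation*}
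f(v)-f(u)\;=\;\frac{S^{uv}(v,z)-S^{uv}(u,z)}{1+\langle b,S^{uv}b\rangle}\;\le\;S^{uv}(v,z)\,.
\end{equation*}
We arrive at an analogue of Simon's inequality \cite{Simon}:
\begin{equation}\label{PT3.2C}
S(x,z)\;\le\;R_m(x,z)+\sum_{\Xi}w(u,v)\,,\qquad w(u,v)\df R_m(x,u)\,S^{uv}(v,z)\,.
\end{equation}
The term $R_m(x,z)$ is negligible by Lemma~\ref{L2.3}(c). Let $M\df\max_\Xi w$. By \eqref{PT3.2A}--\eqref{PT3.2C}, it remains to show that w.o.p.
\begin{equation}\label{PT3.2D}
\sum_\Xi w\;\le\;\Lambda^3(M+m^{-\beta})\,.
\end{equation}

The weights $w$ depend on the edges being summed over, and we decouple them by a coloring. Color each pair $\{u,v\}\subset D$ of length in $[m,\ell)$ red with probability $\Lambda^{-2}$, independently of everything else. Define $S^\circ$ like $S$ but with all red edges removed, and let
\begin{equation*}
Z\df\sum_{(u,v)\in\Xi\ \mathrm{red}}1\wedge\bigl(m^\beta R_m(x,u)S^\circ(v,z)\bigr)\,.
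\end{equation*}
Condition on the coloring and on the states of all pairs that are not red. Then $R_m$ and $S^\circ$ are fixed, and $Z$ is a sum of independent terms in $[0,2]$, one for each red pair. By \eqref{E-3G}, its mean is at most $Cm^{\beta-s}T^2\le1$. Thus $Z\le\lambda^2$ w.o.p. Since $Z\le\abs D^2$, Markov's inequality shows that w.o.p.\ $\Exp[Z\mid\omega]\le2\lambda^2$.

Now fix $\omega$ in this event and in the event of Lemma~\ref{L2.1}. Let $w'(u,v)$ be the part of $w(u,v)$ that comes from paths in $S^{uv}(v,z)$ using no red edge. If $uv$ is red, these paths also occur in $S^\circ(v,z)$, with weights at least as large. Since also $w'\le M$, we obtain
\begin{equation*}
\sum_{(u,v)\in\Xi\ \mathrm{red}}w'(u,v)\;\le\;(M+m^{-\beta})\,Z\,.
\end{equation*}
On the other hand, $w'(u,v)$ does not depend on the color of $uv$. A path with at most $\Lambda^2$ steps of length at least $m$ avoids the red edges with probability at least $(1-\Lambda^{-2})^{\Lambda^2}\ge1/4$. The other paths have negligible total weight by Lemma~\ref{L2.3}(d). Averaging over the coloring, we find that $\frac14\Lambda^{-2}\sum_\Xi w\le2\lambda^2(M+m^{-\beta})$, up to a negligible error. This proves \eqref{PT3.2D}.
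\end{proof}

\section{The case $s>5d/4$}\label{S4}

\subsection{Chains of long edges}
Let $\beta>0$ and $x\in D$. A \emph{chain from $x$ with $n$ edges} consists of scales $\ell_1>\dots>\ell_n$ and pairs $(u_i,v_i)\in D^2$ with $u_iv_i\in\omega_{\ell_{i-1}}\setminus\omega_{\ell_i}$, where $\ell_0\df\infty$. Its \emph{weight} is
\begin{equation*}
W\df\prod_{i=1}^nR_{\ell_i}(v_{i+1},u_i)\,,\qquad v_{n+1}\df x\,.
\end{equation*}
The edges are listed from the longest to the shortest, which reverses the order in \eqref{E-heur}.

\begin{lemma}\label{L4.1}
Fix $K\in\mathbb N$ and $\delta>0$. Uniformly in $x\in D$, with probability at least $1-N^{-d\delta+o(1)}$, every chain from $x$ with at most $K$ edges satisfies $W\le\bigl(N^\delta\prod_i\ell_i^{-\gamma}\bigr)^\beta$.
\end{lemma}

\begin{proof}
Fix $n$ and the scales, for which there are $N^{o(1)}$ choices. Let $\chi_i$ be the indicator of the event that the second bound in \eqref{E-vol} holds for $R_{\ell_i}$ and all starting points. Condition on $\omega_{\ell_1}$. This determines all the $\chi_i$, all the $R_{\ell_i}$, and the admissible pairs $(u_i,v_i)$ for $i\ge2$. For each $u_1$, the conditional mean number of admissible $v_1$ is at most $C\ell_1^{-\alpha}$. We sum over $u_1$ using $\chi_1$, and repeat with $\ell_2,\dots,\ell_n$. The result is
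\begin{equation*}
\Exp\Bigl[\chi_1\cdots\chi_n\sum_{\text{chains}}W^{d/\beta}\Bigr]\;\le\;\lambda^{Cn}\prod_{i=1}^n\ell_i^{-\alpha}\,.
\end{equation*}
W.o.p.\ all the $\chi_i$ equal $1$. Since $\alpha=\gamma d$, Markov's inequality gives the claim.
\end{proof}

\begin{lemma}\label{L4.2}
Let $\gamma>1/4$. There is $K\in\mathbb N$ such that no $L_0,\dots,L_K\in[0,2]$ satisfy
\begin{equation}\label{EL4.2A}
L_0\ge\frac15\,,\qquad L_j\;\ge\;\gamma\sum_{i=j-1}^{K-1}L_i-\frac1K\quad\text{for }1\le j\le K\,.
\end{equation}
\end{lemma}

\begin{proof}
Otherwise, a diagonal limit as $K\to\infty$ gives a sequence in $[0,2]$ with $L_0>0$ and $L_j\ge\gamma\sigma_{j-1}$ for all $j\ge1$, where $\sigma_j\df\sum_{i\ge j}L_i$. All the $L_j$ are positive and all the $\sigma_j$ are finite. The ratios $t_j\df\sigma_j/\sigma_{j-1}\in(0,1)$ satisfy $t_j(1-t_{j+1})\ge\gamma$. Hence $t_j\ge\gamma$. Since $t(1-t)\le1/4$, we also have $t_j\ge4\gamma\,t_{j+1}$, which forces $t_j\to0$. This is a contradiction.
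\end{proof}

\subsection{The Harnack inequality}
In view of Example~\ref{E1.2}, the function is required to be harmonic in a much larger box than the one on which its values are compared.

\begin{theorem}\label{T4.3}
Let $s>5d/4$ and $\beta>0$. There is $a\in(0,1)$ such that, with probability at least $1-N^{-c}$, every $h\colon\Zd\to[0,\infty)$ that is harmonic on $D$ satisfies
\begin{equation*}
\max_{B_r}h\;\le\;\exp\bigl(C(\log r)^{3/4}\bigr)\,\min_{B_r}h\,,\qquad r\df N^a\,.
\end{equation*}
\end{theorem}

\begin{proof}
Take $K$ from Lemma~\ref{L4.2}, and put $\delta\df1/(3K)$ and $a\df\min\{\delta/2,\delta/\gamma\}\le1/6$. We work on the event on which
\begin{itemize}
\item the conclusions of Sections~\ref{S2} and~\ref{S3} hold;
\item the conclusion of Lemma~\ref{L4.1} holds for all $x\in B_r$;
\item no edge joins $B_{N^{1/5}}$ to $\Zd\setminus B_N$.
\end{itemize}
Its complement has probability at most $N^{-d\delta/2+o(1)}+CN^{d/5-\alpha}\le N^{-c}$.

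Let $\tilde h$ equal $h$ on $B_N$, vanish off $D$, and be harmonic on $D\setminus B_N$. Then $\tilde h\le h$ by the maximum principle. So $-\Lg\tilde h$ is nonnegative on $D$, and vanishes there except at vertices of $B_N$ with a neighbor outside $B_N$. Hence on $B_N$ the function $h$ is a nonnegative combination of the $G(\cdot,z)$ with $z\in B_N\setminus B_{N^{1/5}}$. It therefore suffices to prove, for a large constant $C_2$, that
\begin{equation}\label{PT4.3A}
G(x,z)\;\le\;\Lambda^{C_2(K+1)}G(y,z)\qquad\text{for all }x,y\in B_r\,,\ z\in B_N\setminus B_{N^{1/5}}\,.
\end{equation}
The constants $C$ below do not depend on $C_2$.

Suppose that \eqref{PT4.3A} fails for some $x,y,z$. Starting with $u_0\df z$ and $\ell_0\df\infty$, we construct points $u_i\in B_N$ and scales $\ell_i$ such that $\abs{u_i-x}\le\ell_i\Lambda^2$ and
\begin{equation}\label{PT4.3B}
R_{\ell_i}(x,u_i)\;\ge\;\Lambda^{C_2(K+1-i)}\,G(y,u_i)\,.
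\end{equation}
Put $n_i\df r+\abs{u_i-x}$. For $i\le K$, \eqref{PT4.3B} and Theorem~\ref{T3.1} give
\begin{equation}\label{PT4.3C}
R_{\ell_i}(x,u_i)\;\ge\;\Lambda^{C_2-C}\,n_i^{-\beta}\,.
\end{equation}

We stop if $i=K$ or $\abs{u_i-x}<r$. Otherwise, let $\ell_{i+1}$ be the largest scale not exceeding $\abs{u_i-x}\Lambda^{-3}$, so that $n_i/(4\Lambda^3)\le\ell_{i+1}<\ell_i$. Apply Theorem~\ref{T3.2} with $m=\ell_{i+1}$ and $\ell=\ell_i$. If $C_2$ is large, \eqref{PT4.3C} shows that the term $\Lambda^Cm^{-\beta}$ is at most $R_{\ell_i}(x,u_i)/2$. So there is an edge $u_{i+1}v_{i+1}\in\omega_{\ell_i}\setminus\omega_{\ell_{i+1}}$ with
\begin{equation}\label{PT4.3D}
R_{\ell_i}(x,u_i)\;\le\;\Lambda^C\,R_{\ell_{i+1}}(x,u_{i+1})\,R_{\ell_i}(v_{i+1},u_i)\,.
\end{equation}
By \eqref{PT4.3C} and Lemma~\ref{L2.3}(a), both Green matrix entries on the right are at least $N^{-\beta-1}$. Lemma~\ref{L2.3}(c) then gives $\abs{u_{i+1}-x}\le\ell_{i+1}\Lambda^2\le2N/\Lambda$, so $u_{i+1}\in B_N$. Lemma~\ref{L2.4} gives $R_{\ell_i}(v_{i+1},u_i)\le\Lambda\,G(v_{i+1},u_i)$, which is trivial when $i=0$. Since $G(\cdot,u_i)$ is superharmonic on $D$, we have $G(v_{i+1},u_i)\le\deg(u_{i+1})\,G(u_{i+1},u_i)$. With \eqref{E-3G}, these bounds yield
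\begin{equation*}
G(y,u_{i+1})\,R_{\ell_i}(v_{i+1},u_i)\;\le\;\Lambda^2\,G(y,u_i)\,.
\end{equation*}
Combining this with \eqref{PT4.3B} and \eqref{PT4.3D}, we obtain \eqref{PT4.3B} for $i+1$, provided $C_2$ is large.

Let $k$ be the index at which we stop. Then $1\le k\le K$, because $\abs{z-x}\ge N^{1/5}-r\ge r$. For $1\le j\le k$, the edges with indices $j,\dots,k$ form a chain from $x$. By \eqref{PT4.3C} and repeated use of \eqref{PT4.3D}, its weight is at least $\Lambda^{-C}n_j^{-\beta}$. Put $L_i\df\log n_i/\log N$ for $i\le k$. Lemma~\ref{L4.1} and $\ell_{i+1}\ge n_i/(4\Lambda^3)$ give
\begin{equation*}
L_j\;\ge\;\gamma\sum_{i=j-1}^{k-1}L_i-\delta-o(1)\,,\qquad1\le j\le k\,.
\end{equation*}
Also $L_0\ge1/5$, since $n_0\ge\abs z$. If $k=K$, we have a solution of \eqref{EL4.2A}. If $k<K$, then $n_k<2r$, so $\gamma L_k\le\delta+o(1)$, and setting $L_i\df0$ for $i>k$ again gives a solution. This contradicts Lemma~\ref{L4.2} and proves \eqref{PT4.3A}.
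\end{proof}

\subsection{The Liouville property}
The next lemma is an instance of the entropy method of \cite{BDKY}. We include the proof because the steps of the walk may have only small moments.

\begin{lemma}\label{L4.4}
Let $s>d$ and $\eta\df(\alpha\wedge1)/2$. Almost surely, every harmonic function on $\omega$ with $h(x)=O(\abs x^{\eta/4})$ as $\abs x\to\infty$ is constant.
\end{lemma}

\begin{proof}
Let $(X_n)$ be the simple random walk from $0$, with transition matrix $P$. Let $\widehat\Exp$ denote expectation when the law of $\omega$ is biased by $\deg0$. Under this law the environment seen from $X_n$ is stationary. Since $\widehat\Exp\abs{X_1}^\eta<\infty$, subadditivity gives $\widehat\Exp\abs{X_n}^\eta\le Cn$. Comparing $P^n(0,\cdot)$ with the probability distribution proportional to $(1+\abs x)^{-d-1}$, we get
\begin{equation*}
H_n\df-\widehat\Exp\log P^n(0,X_n)\;\le\;C+(d+1)\,\widehat\Exp\log(1+\abs{X_n})\;\le\;C\log(n+2)\,.
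\end{equation*}
Put
\begin{equation*}
\Delta_n^2\df\frac1{\deg0}\sum_{v\sim0}\sum_y\Bigl(\sqrt{P^{n-1}(v,y)}-\sqrt{P^n(0,y)}\Bigr)^2,\qquad M_n\df\sum_yP^n(0,y)(1+\abs y)^{\eta/2}\,.
\end{equation*}
By stationarity, $H_n-H_{n-1}$ is the mean relative entropy of $P^{n-1}(X_1,\cdot)$ with respect to $P^n(0,\cdot)$. It is therefore at least $\widehat\Exp\Delta_n^2$. Hence $\widehat\Exp\Delta_n^2\le C/n$ for infinitely many $n$, while $\widehat\Exp M_n\le C\sqrt n$. By the Cauchy--Schwarz inequality and Fatou's lemma, $\liminf_n\Delta_n\sqrt{M_n}=0$ a.s.

Let $h$ be harmonic with $\abs{h(y)}\le(1+\abs y)^{\eta/4}$, and let $v\sim0$. Since $P^{n-1}(v,\cdot)\le\deg(0)P^n(0,\cdot)$, the Cauchy--Schwarz inequality gives
\begin{equation*}
\abs{h(v)-h(0)}=\Bigl|\sum_y\bigl(P^{n-1}(v,y)-P^n(0,y)\bigr)h(y)\Bigr|\;\le\;2\deg(0)\,\Delta_n\sqrt{M_n}\,.
\end{equation*}
So $h(v)=h(0)$. By translation invariance, a.s.\ the same holds across every edge.
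\end{proof}

\begin{theorem}\label{T4.5}
Under Assumption~\ref{A1.1} with $s>5d/4$, almost surely every nonnegative harmonic function on $\omega$ is constant.
\end{theorem}

\begin{proof}
If $\beta\le0$, then $d\le2$ and $s\ge2d$. In this case $\omega$ is a.s.\ recurrent \cite{Baumler,Berger}, and the claim follows. If $\beta>0$, the Borel--Cantelli lemma shows that a.s.\ the conclusion of Theorem~\ref{T4.3} holds for all large $N=2^j$. Every nonnegative harmonic function then satisfies $h(x)\le h(0)\abs x^{o(1)}$, and is constant by Lemma~\ref{L4.4}.
\end{proof}

\section{The case $s\le5d/4$}\label{S5}

In this section $\alpha\le d/4$, so $\beta>0$. We add to $\omega$ an independent infinite chain of edges, and show that the resulting graph has a law absolutely continuous with respect to that of $\omega$. We then solve for the currents through the added edges.

Let $\cG$ be the Green function of $-\Lg$ on all of $\Zd$, the increasing limit of $G$ as $N\to\infty$.

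\begin{lemma}\label{L5.1}
W.o.p., $\cG(0,0)\le\lambda^C$ and $\cG(0,\cdot)\ge\Lambda^{-C}N^{-\beta}$ on $B_N$. If $\zeta$ is a random point of $B_N$, independent of $\omega$, with $\max_z\Prob(\zeta=z)\le CN^{-d}$, then
\begin{equation*}
\Prob\bigl(\cG(0,\zeta)>\Lambda^2N^{-\beta}\bigr)\;\le\;\Lambda^{-1}\,.
\end{equation*}
\end{lemma}

\begin{proof}
The lower bound follows from Theorem~\ref{T3.1}. W.o.p., the event of Lemma~\ref{L2.1} holds with $2^jN$ in place of $N$ for all $j\ge0$ simultaneously. Let $f$ be finitely supported. Summing \eqref{E-child} over the successive doublings of $D^*$ gives $f_{D^*}^2\le\lambda^CN^{-\beta}\En(f)$. Summing it also over the dyadic subcubes of $D^*$ containing $0$ gives $f(0)^2\le\lambda^C\En(f)$. For finitely supported $g\ge0$ we have $\langle g,\cG g\rangle=\sup_f\langle g,f\rangle^2/\En(f)$. So on this event
\begin{equation*}
\cG(0,0)\le\lambda^C\,,\qquad\sum_{u,v\in D^*}\cG(u,v)\le\lambda^CN^{2d-\beta}\,.
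\end{equation*}
Let $Y$ be uniform on $B_N$ and independent of $(\omega,\zeta)$. Then $\cG(0,\zeta)$ has the same law as $\cG(Y,Y+\zeta)$. On the above event, the conditional mean of the latter given $\omega$ is at most $\lambda^CN^{-\beta}$. Markov's inequality completes the proof.
\end{proof}

In particular, $\cG$ is a.s.\ finite.

\subsection{Adding a chain}
Define
\begin{equation*}
\sigma_k\df2^k\sqrt k\,,\quad L_k\df\sigma_k-\sigma_{k-1}\,,\quad N_k\df e^{L_k}\,,\quad r_k\df e^kN_k^{1/4}\,,\quad\Lambda_k\df\exp(L_k^{3/4})\,.
\end{equation*}
Then $L_{k+1}/L_k\to2$, so $r_{k+1}=N_k^{1/2+o(1)}$. The concavity of the square root leaves room in \eqref{E-heur} even when $\gamma=1/4$:
\begin{equation}\label{E-slack}
L_{k-1}-\tfrac14\sigma_k\;=\;2^{k-2}\bigl(2\sqrt{k-1}-\sqrt{k-2}-\sqrt k\,\bigr)\;\ge\;2^{k-4}k^{-3/2}\,.
\end{equation}

Fix a large integer $k_0$, and let $y_{k_0-1}\df0$. For $k\ge k_0$ put
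\begin{equation*}
x_k\df y_{k-1}+\xi_k\,,\qquad y_k\df x_k+\zeta_k\,.
\end{equation*}
Here $\xi_k$ is uniform on $B_{r_k}$, and $\zeta_k$ takes values in $\{N_k\le\abs z\le2N_k\}$ with probabilities proportional to $\vartheta_z\df-\log(1-p_z)$. These variables are independent of each other and of $\omega$. Let $\omega^+$ be the graph $\omega$ together with the edges $x_ky_k$, $k\ge k_0$.

\begin{lemma}\label{L5.2}
The law of $\omega^+$ is absolutely continuous with respect to the law of $\omega$.
\end{lemma}

\begin{proof}
Realize the edges of length at least $N_{k_0}$ as the support of a Poisson process $\Pi$ on pairs, with intensity $\vartheta_{u-v}$. Let $\mathcal A_k(y)$ be the set of pairs $(u,v)$ with $u\in B_{r_k}(y)$ and $N_k\le\abs{v-u}\le2N_k$. Since $2r_k<N_k$, these are distinct as unordered pairs. Their total intensity $m_k$ does not depend on $y$, and since $\alpha\le d/4$,
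\begin{equation*}
m_k\;\ge\;c\,r_k^dN_k^{-\alpha}\;\ge\;c\,e^{dk}\,.
\end{equation*}

Let $\mathsf Q$ be the joint law of $\Pi+\sum_k\delta_{x_ky_k}$ and the sequence $(x_k,y_k)$. Define a second law $\mathsf P$ on the same space as follows. Sample $\Pi$, and recursively choose $(x_k,y_k)$ uniformly among the $n_k$ points of $\Pi$ in $\mathcal A_k(y_{k-1})$, making a fixed default choice if $n_k=0$. The ranges of lengths are disjoint. So under $\mathsf P$ the $n_k$ are independent Poisson variables with means $m_k$.

Consider the $\sigma$-field generated by the points of length at most $2N_k$ and the chosen pairs up to index $k$. Apply at each step the Mecke identity $\Exp\sum_{b\in\Pi}F(\Pi,b)=\sum_b\vartheta_b\,\Exp F(\Pi+\delta_b,b)$, where $b$ runs over pairs. It shows that on this $\sigma$-field $d\mathsf Q/d\mathsf P=\prod_{j=k_0}^kn_j/m_j$. This martingale has second moment $\prod_j(1+1/m_j)$, which is bounded in $k$. Hence $\mathsf Q\ll\mathsf P$, and the claim follows by taking marginals.
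\end{proof}

We order the points of the chain as $x_{k_0},y_{k_0},x_{k_0+1},y_{k_0+1},\dots$, and set
\begin{equation*}
a_k\df\cG(y_k,x_{k+1})\,,\qquad\Gamma_k\df1+\cG(x_k,x_k)+\cG(y_k,y_k)\,.
\end{equation*}
Here $\cG$ is still the Green function of $\omega$.

\begin{lemma}\label{L5.3}
If $k_0$ is large, the following hold with probability at least $1/2$, simultaneously for all $k\ge k_0$. The pair $x_ky_k$ is not an edge of $\omega$,
\begin{equation}\label{EL5.3A}
\Gamma_k\le\Lambda_k\,,\qquad\Lambda_k^{-C}r_{k+1}^{-\beta}\le a_k\le4^{-k}\,,
\end{equation}
and for every point $q$ of the chain that precedes $y_k$,
\begin{equation}\label{EL5.3B}
\max\{\cG(q,y_k),\,\cG(q,x_{k+1})\}\;\le\;\epsilon_k\df\Lambda_k^3N_k^{-\beta}\,.
\end{equation}
\end{lemma}

\begin{proof}
The chain is independent of $\omega$. So for two of its points $q,q'$, the variable $\cG(q,q')$ has the law of $\cG(0,q'-q)$. If $q$ precedes $y_k$, then $y_k-q$ and $x_{k+1}-q$ lie in $B_{3N_k}$. Each is the sum of $\zeta_k$ and an independent vector, so its law has point masses at most $CN_k^{-d}$. Lemma~\ref{L5.1}, with $N$ the least power of $2$ exceeding $3N_k$, gives \eqref{EL5.3B} and the bound on $\Gamma_k$. With $N$ the least power of $2$ exceeding $r_{k+1}$, and $\zeta=\xi_{k+1}$, it gives the bounds on $a_k$. Finally, $x_ky_k\in\omega$ with probability at most $CN_k^{-s}$. The total failure probability at index $k$ is at most $Ck\exp(-cL_k^{3/4})$, which is summable.
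\end{proof}

\subsection{Construction of the harmonic function}

\begin{theorem}\label{T5.4}
Under Assumption~\ref{A1.1} with $d<s\le5d/4$, almost surely $\omega$ carries a nonconstant positive harmonic function.
\end{theorem}

\begin{proof}
By compactness, such a function exists if and only if there are $x$ and $n$ with the following property: for every $r$, some $h\ge0$ is harmonic on $B_r$ with $h(0)=1$ and $\abs{h(x)-1}\ge1/n$. So its existence is a measurable event. It is translation invariant, and hence has probability $0$ or $1$. By Lemma~\ref{L5.2}, it suffices to construct the function on $\omega^+$, on the event of Lemma~\ref{L5.3}.

We look for it in the form
\begin{equation}\label{PT5.4A}
h\;=\;\sum_{j\ge k_0}c_j\,g_j\,,\qquad g_j\df\cG(\cdot,x_j)-\cG(\cdot,y_j)\,.
\end{equation}
If the series converges, then $-\Lg h=\sum_jc_j(\Ind_{\{x_j\}}-\Ind_{\{y_j\}})$ on $\omega$. So $h$ is harmonic on $\omega^+$ provided that $h(y_k)-h(x_k)=c_k$ for all $k$. The matrix $M_{kj}\df g_j(y_k)-g_j(x_k)$ is symmetric, and these equations can be written as
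\begin{equation}\label{PT5.4B}
a_k\,c_{k+1}\;=\;\Gamma_k\,c_k-\sum_jE_{kj}\,c_j\,,\qquad k\ge k_0\,.
\end{equation}
Here $E_{kk}\df2\cG(x_k,y_k)$, $E_{k,k+1}\df M_{k,k+1}-a_k$, and $E_{kj}\df M_{kj}$ otherwise. The sequence $\epsilon_k$ is decreasing for $k\ge k_0$, so \eqref{EL5.3B} gives
\begin{equation}\label{PT5.4C}
\abs{E_{kj}}\;\le\;\begin{cases}4\epsilon_{j-1}&\text{if }j>k\,,\\ 2\epsilon_k&\text{if }j=k\,,\\ 4\epsilon_{k-1}+a_{k-1}\Ind_{\{j=k-1\}}&\text{if }j<k\,.\end{cases}
\end{equation}

Let $b_{k_0}\df1$ and $b_{k+1}\df\Gamma_kb_k/a_k$. This increasing sequence solves \eqref{PT5.4B} without the error terms. By \eqref{EL5.3A},
\begin{equation*}
\log b_j\;\le\;CL_j^{3/4}+\beta\sum_{i=k_0+1}^j\log r_i\;\le\;CL_j^{3/4}+\beta j^2+\tfrac14\beta\sigma_j\,.
\end{equation*}
Since $L_j\le2^j\sqrt j$, \eqref{E-slack} shows that for $k_0$ large and all $j>k_0$,
\begin{equation}\label{PT5.4D}
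b_j\,\epsilon_{j-1}\;\le\;\exp\bigl(CL_j^{3/4}+\beta j^2-\beta\,2^{j-4}j^{-3/2}\bigr)\;\le\;4^{-j}\,.
\end{equation}
In particular $\epsilon_{j-1}\le4^{-j}$. By \eqref{PT5.4C}, \eqref{PT5.4D} and $a_k\le4^{-k}$,
\begin{equation}\label{PT5.4E}
\sum_j\abs{E_{kj}}\,b_j\;\le\;Ck\,4^{-k}b_k\;\le\;2^{-k}b_k\,.
\end{equation}

Substitute $c_k=b_kt_k$ with $t_{k_0}=1$. Then \eqref{PT5.4B} becomes
\begin{equation*}
t_k\;=\;1-\sum_{i=k_0}^{k-1}\frac1{\Gamma_ib_i}\sum_jE_{ij}\,b_j\,t_j\,,\qquad k\ge k_0\,.
\end{equation*}
By \eqref{PT5.4E}, the right side is an affine map of $\ell^\infty$ whose linear part has norm at most $1/4$. Its fixed point satisfies $\abs{t_k-1}\le1/3$. Thus \eqref{PT5.4B} has a solution with $\frac23b_k\le c_k\le\frac43b_k$.

By \eqref{EL5.3B} and \eqref{PT5.4D}, the series $\sum_jc_j(\cG(u,x_j)+\cG(u,y_j))$ converges for $u=x_{k_0}$. Since $\cG(v,\cdot)\le\deg(u)\,\cG(u,\cdot)$ whenever $u\sim v$, it converges for every $u$. So \eqref{PT5.4A} defines a harmonic function on $\omega^+$. It is not constant, because $h(y_k)-h(x_k)=c_k>0$.

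It remains to check positivity. By \eqref{PT5.4E}, the sum in \eqref{PT5.4B} is at most $c_k$ in absolute value. Hence $a_kc_{k+1}\ge\cG(y_k,y_k)\,c_k$. The second inequality in \eqref{E-3G} passes to the limit $\cG$, and gives
\begin{equation*}
c_{k+1}\,\cG(\cdot,x_{k+1})\;\ge\;\frac{a_kc_{k+1}}{\cG(y_k,y_k)}\,\cG(\cdot,y_k)\;\ge\;c_k\,\cG(\cdot,y_k)\,.
\end{equation*}
Regrouping the terms of \eqref{PT5.4A}, we conclude that $h\ge\cG(\cdot,x_{k_0})>0$.
\end{proof}

\section{Concluding remarks}

The conclusion of Theorem~\ref{T4.3} cannot hold for $s\le5d/4$, since it implies the strong Liouville property. Its range of exponents is therefore sharp. By Lemma~\ref{L4.4}, the functions in Theorem~\ref{T5.4} grow at least like a power of $\abs x$ along some sequence. We have not described the Martin boundary for $s\le5d/4$. It is natural to ask whether every nonconstant minimal harmonic function arises from a chain of long edges.

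Assumption~\ref{A1.1}(a) provides connectivity and the Poincar\'e inequality at small scales, and at all scales when $\alpha\ge2$. We expect the same threshold on the infinite cluster of a supercritical model in which lattice edges may be absent, but we do not prove this.

\end{document}
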